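\documentclass[10pt]{amsart}
\usepackage{amssymb,amsfonts,enumitem,fullpage}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Qp}{\overline{\mathbb{Q}}_p}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\rb}{\bar\rho}
\newcommand{\Rps}{R^{\mathrm{ps}}}
\newcommand{\lb}{[\![}
\newcommand{\rbb}{]\!]}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Sym}{Sym}

\newtheorem{thm}{Theorem}[subsection]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{eg}[thm]{Example}
\theoremstyle{remark}
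\newtheorem{rem}[thm]{Remark}
\makeatletter
\let\c@equation\c@thm
\makeatother
\numberwithin{equation}{subsection}

\title{Ordinary Pseudorepresentations and Hecke Algebras in Arbitrary Rank}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove an integral $R=\T$ theorem for residually reducible, conjugate self-dual, ordinary pseudorepresentations with a Steinberg place. The dimension and the number of residual constituents are arbitrary, and no Selmer group is assumed to be zero or cyclic. The Hecke algebra is the quotient of a complete intersection by a group of signs. We compute its dualizing module, and find that a purely local sign condition forces it to be Gorenstein. We also show that its rank is at least exponential in the ranks of the residual Selmer groups.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Wake and Wang Erickson \cite{WWE} identified the Eisenstein component of Hida's Hecke algebra with a deformation ring of $2$-dimensional ordinary pseudorepresentations, and showed that it is Gorenstein. They suggested that Hecke algebras should be compared with coarse moduli of Galois representations. Their theorem assumes the vanishing of a part of a class group, as in Vandiver's conjecture. The assumption makes a module of extensions cyclic, and this brings Wiles's numerical criterion into play.

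In this paper we confirm their suggestion in every dimension $n$, for a class of reducible residual representations, with no hypothesis on class groups or Selmer groups. We work over a CM field, with
\[
\rb=\rb_1\oplus\dots\oplus\rb_d
\]
a sum of distinct, irreducible, conjugate self-dual representations. We impose the ordinary condition at $p$, the Steinberg condition at a non-empty set $\Sigma$ of places, and no condition at the other ramified places. The hypotheses are listed in \S\ref{ss:residual}. We prove that the universal pseudodeformation ring $\Rps$ is isomorphic to the Hida Hecke algebra $\T$, and that both are free over the Iwasawa algebra $\Lambda$ (Theorem \ref{thm:main}). Nilpotents are not discarded and $p$ is not inverted.

We then determine the dualizing module of $\T$ (Theorem \ref{thm:dual}). At a place of $\Sigma$, the eigenvalues of Frobenius form a geometric progression, and each of its two ends belongs to one of the $\rb_i$. If every $\rb_i$ receives an even number of ends, then $\T$ is Gorenstein, however large the Selmer groups are. For $d=2$ we compute the Cohen--Macaulay type of $\T$ in all cases (Corollary \ref{cor:type}). When the parity is odd, a vanishing condition like Vandiver's reappears, and it is now necessary for Gorensteinness (see also Corollary \ref{cor:vandiver}). Finally, we obtain a quantitative converse to Ribet's method: if the Selmer groups of the $\Hom(\rb_j,\rb_i)$, for $i<j$, have total dimension $s$, then in every weight at least $2^{s-d+1}$ cuspidal representations are congruent to $\rb$ (Theorem \ref{thm:count}).

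\subsection{Reducible residual representations in higher rank}
Integral $R=\T$ theorems for reducible $\rb$ have mostly concerned dimension $2$; see \cite{SW97,WWE}, and \cite{LMP,HPW} for recent work. Berger and Klosin \cite{BK} gave a criterion in any dimension, for two constituents, under uniqueness hypotheses on the residual extensions and on the deformations of the constituents.

The closest work to ours is that of Thorne \cite{Th15} and of Allen, Newton and Thorne \cite{ANT}, who extended the method of Skinner and Wiles \cite{SW99} to dimension $n$. They prove that certain deformation rings are finite over $\Lambda$ and that their points of classical weight are automorphic. These statements do not see nilpotents or $\Lambda$-torsion, and both must be controlled before one can read the structure of $\T$ from Galois cohomology.

Our results have two real limitations. We do not treat constituents that are exchanged by the duality, so the theorem of \cite{WWE} is not a special case of ours. We also do not remove the Steinberg place, which we inherit from \cite{ANT}. Because of it, the reducible locus has positive codimension, and $\T$ has no endoscopic family as a component.

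\subsection{Outline of the proof}
We do not use a numerical criterion, since $\T$ need not be a complete intersection. A polarized $\rb$ as above has the finite automorphism group $\Delta=\{\pm1\}^d$. It therefore has a deformation ring $R$, and $\Rps=R^\Delta$; this description of the ring of traces is due to \cite{Th15,ANT}. We give a $\Delta$-equivariant presentation of $R$. The finiteness theorem of \cite{ANT} makes $R$ a complete intersection that is free over $\Lambda$. The vanishing of adjoint Selmer groups \cite{NT23,Th22} makes its classical fibers reduced, and $\Rps\cong\T$ follows. These cited theorems are the deep inputs. For irreducible $\rb$, this way of combining finiteness with generic smoothness goes back to B\"ockle \cite{Bo} and Allen \cite{Al}.

The applications come from counting generators and relations in each eigenspace of $\Delta$. The difference of the two numbers is local. Outside the trivial eigenspace, the terms at $p$ and at infinity cancel, and only $\Sigma$ contributes. This difference determines the action of $\Delta$ on the dualizing module of $R$. The resulting criterion is modeled on Watanabe's theorem on rings of invariants \cite{Wa}.

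\section{Background: Galois representations and Hecke algebras}

Let $F$ be an imaginary CM field with maximal totally real subfield $F^+$, and fix a complex conjugation $c\in G_{F^+}$. Let $n\geq2$, let $p>\max(n,3)$ be prime, and fix $\iota:\Qp\cong\mathbb{C}$. Let $\cO$ be the ring of integers of a sufficiently large finite extension of $\Q_p$, with uniformizer $\varpi$ and residue field $k$. A \emph{coefficient ring} is a complete Noetherian local $\cO$-algebra with residue field $k$. The cyclotomic character $\epsilon$ has Hodge--Tate weight $-1$.

We use the group $\cG_n$ of \cite[\S2.1]{CHT}. A \emph{polarized representation} over $B$ is a continuous homomorphism $r:G_{F^+}\to\cG_n(B)$ with multiplier $\epsilon^{1-n}\delta_{F/F^+}^n$, such that $G_F$ is the preimage of the identity component. Equivalently, it is a representation $\rho:G_F\to\GL_n(B)$ together with a perfect symmetric pairing on $B^n$ such that
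\[
\langle\rho(\gamma)x,\rho(c\gamma c)y\rangle=\epsilon^{1-n}(\gamma)\langle x,y\rangle .
\]

We write RACSDC for a regular algebraic, conjugate self-dual, cuspidal automorphic representation $\Pi$ of $\GL_n(\mathbb{A}_F)$. Its Galois representation $\rho_\Pi$ admits a polarization \cite{BC11}. At every finite place, the Weil--Deligne representation of $\rho_\Pi$ is pure, and its Frobenius semisimplification corresponds to the local component of $\Pi$ \cite{Ca12,Ca14}.

\subsection{The residual representation}\label{ss:residual}
Let $S$ be a finite set of finite places of $F^+$, all split in $F$, containing the set $S_p$ of places above $p$. For $v\in S$, choose a place $\tilde v$ of $F$ above $v$. Write $G_v\supset I_v$ for its decomposition and inertia groups, and $q_v$ for its norm. Let $G$ be the Galois group over $F^+$ of the maximal extension of $F$ unramified outside $S$.

Fix a non-empty subset $\Sigma\subset S\smallsetminus S_p$. Fix an $\iota$-ordinary RACSDC representation $\pi$ that is unramified outside $S$ and is an unramified twist of the Steinberg representation above at least one $v_0\in\Sigma$. Let $\rb=\bigoplus_{i=1}^d\rb_i$ be the semisimplified reduction of $\rho_\pi$, with $\rb_i$ absolutely irreducible of dimension $n_i$. We assume the following throughout.
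\begin{enumerate}[label=(\alph*)]
\item We have $\rb_i^c\cong\rb_i^\vee\otimes\bar\epsilon^{1-n}$ for each $i$. The restrictions of the $\rb_i$ to $G_{F(\zeta_p)}$ are absolutely irreducible and pairwise non-isomorphic.
\item The field cut out by $\ad\rb$ does not contain $\zeta_p$, and $F\not\subset F^+(\zeta_p)$. The representation $\rb$ is not induced from a proper subgroup, and its image has no quotient of order $p$.
\item For $v\in S_p$, we are given a $G_v$-stable full flag in $\rb$. Its graded characters $\bar\chi_{v,1},\dots,\bar\chi_{v,n}$, listed starting from the stable line, are distinct, and $\bar\chi_{v,a}/\bar\chi_{v,b}\neq\bar\epsilon$ for $a\leq b$.
\item For $v\in\Sigma$, the order of $q_v$ modulo $p$ exceeds $n$, and the semisimplification of $\rb|_{G_v}$ is an unramified twist of $1\oplus\bar\epsilon\oplus\dots\oplus\bar\epsilon^{n-1}$.
\end{enumerate}
Conditions (a) and (b) are those of \cite{ANT}. Conditions (c) and (d) will make our local conditions formally smooth.

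A polarized representation over $\Qp$ can be conjugated into $\cG_n(\overline{\Z}_p)$. If its reduction has semisimplification $\rb$, then (a) implies that the reduction is Schur in the sense of \cite[\S2.1]{CHT}. It is then semisimple on $G_F$, and unique up to $\GL_n(\bar k)$-conjugacy \cite[Lem.\ 2.1.5, 2.1.7]{CHT}. We fix such a polarized representation $\bar r$ over $k$, in a basis adapted to $\bigoplus\rb_i$. The summands are orthogonal, so the group $\Delta=\{\pm1\}^d$ of block scalar matrices centralizes $\bar r$. Let $e_1,\dots,e_d$ be its coordinate characters.

By (a), the $G_{F(\zeta_p)}$-invariants of $\ad\bar r$ are the block scalars. The group $G_F$ acts trivially on them, and $c$ acts by $-1$. Since $\zeta_p\notin F$, we get
\begin{equation}\label{eq:H0}
H^0(G,\ad\bar r)=H^0(G,\ad\bar r(1))=0.
\end{equation}

\subsection{Iwasawa algebra and Hecke algebra}
The case $a=b$ of (c) says that $\zeta_p\notin F_{\tilde v}$ for $v\in S_p$. So the group $U^1_v$ of principal units of $F_{\tilde v}$ is torsion-free, and
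\[
\Lambda=\cO\lb\textstyle\prod_{v\in S_p}(U_v^1)^n\rbb
\]
is a power series ring over $\cO$ in $D=n[F^+:\Q]$ variables. By class field theory, it carries the universal characters $\psi_{v,a}:I_v\to\Lambda^\times$ that lift $\bar\chi_{v,a}|_{I_v}$ and extend to $G_v$.

A continuous $\cO$-algebra map $x:\Lambda\to\Qp$ is \emph{arithmetic} if there are integers $h_{\tau,1}<\dots<h_{\tau,n}$, for each $v\in S_p$ and each $\tau:F_{\tilde v}\to\Qp$, such that $x\circ\psi_{v,a}$ corresponds to $u\mapsto\prod_\tau\tau(u)^{-h_{\tau,a}}$ on an open subgroup of $U_v^1$. Arithmetic points are stable under twists by characters of finite order, so they are Zariski dense.

If $\Pi$ is $\iota$-ordinary, then $\rho_\Pi$ is \emph{ordinary}: at each place above $p$ it has a stable full flag whose graded characters have the form just described on an open subgroup of inertia \cite[\S2]{Th15}. Let $\cA$ be the set of $\iota$-ordinary RACSDC representations $\Pi$ such that
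\begin{itemize}[leftmargin=2em]
\item $\Pi$ is unramified outside $S$, and is an unramified twist of the Steinberg representation above $\Sigma$;
\item the semisimplified reduction of $\rho_\Pi$ is $\rb$, and for $v\in S_p$ the graded characters of the ordinary flag reduce to $\bar\chi_{v,1},\dots,\bar\chi_{v,n}$, in this order.
\end{itemize}
The graded characters define an arithmetic point of $\Lambda$, which we call the \emph{weight} of $\Pi$.

\begin{defn}
The Hida Hecke algebra $\T$ is the $\Lambda$-subalgebra of $\prod_{\Pi\in\cA}\Qp$ generated by the Hecke operators away from $S$. That is, it is generated by the coefficients of the characteristic polynomials of $(\rho_\Pi(\mathrm{Frob}_w))_\Pi$, for the finite places $w$ of $F$ not above $S$.
\end{defn}

\subsection{Automorphy, finiteness and adjoint Selmer groups}
We use three known theorems.

\begin{thm}[{\cite[Thm.\ 6.1]{ANT}}]\label{thm:ANT1}
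Assume (a) and (b). Let $\rho:G_F\to\GL_n(\Qp)$ be continuous, semisimple, finitely ramified and ordinary, with $\rho^c\cong\rho^\vee\otimes\epsilon^{1-n}$ and with semisimplified reduction $\rb$. Suppose that the semisimplification of $\rho|_{G_{v_0}}$ is an unramified twist of $1\oplus\epsilon\oplus\dots\oplus\epsilon^{n-1}$. Then $\rho\cong\rho_\Pi$ for an $\iota$-ordinary RACSDC representation $\Pi$.
\end{thm}

The next theorem will be applied over an extension of $F$, where (c) and (d) do not hold. In it, $\Lambda$ is given by the same formula, but need not be a domain.

\begin{thm}[{\cite[Thm.\ 6.2]{ANT}}]\label{thm:ANT2}
Assume (a) and (b). Suppose that $\rb|_{G_v}$ is trivial for $v\in S$, that $q_v\equiv1\pmod p$ for $v\in S\smallsetminus S_p$, and that $[F_{\tilde v}:\Q_p]>n^2$ for $v\in S_p$. Consider polarized deformations of $\bar r$ to $\Lambda$-algebras, unramified outside $S$, with the local conditions $R_v^\triangle$ for $v\in S_p$ and $R^{\mathrm{St}}_{v_0}$ at $v_0$. Their universal ring is finite over $\Lambda$.
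\end{thm}

We need only know the $\Qp$-points of these local rings \cite[\S3.3]{Th15}. Those of $R_v^\triangle$ are the lifts, together with a point of $\Lambda$, that have a stable full flag on whose graded pieces inertia acts by the given characters. Those of $R_{v_0}^{\mathrm{St}}$ are the lifts with unipotent inertia in which the eigenvalues of Frobenius form a geometric progression of ratio $q_{v_0}$.

\begin{thm}[Thorne \cite{Th22}, extending \cite{NT23}]\label{thm:adj}
Let $\Pi$ be RACSDC, and let $r$ be a polarization of $\rho_\Pi$. If $\rho_\Pi|_{G_{F(\zeta_{p^\infty})}}$ is irreducible, then $H^1_f(F^+,\ad r)=0$.
\end{thm}

A pure Weil--Deligne representation has no non-zero map to its Tate twist. Hence $H^1_f=H^1$ for $\ad r$ at places away from $p$, and $H^1_f=H^1_g$ at places above $p$. So Theorem \ref{thm:adj} says that a class in $H^1(G,\ad r)$ which is de Rham above $p$ is zero.

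\section{Ordinary Pseudorepresentations}

We now define the pseudodeformation ring. As in \cite{WWE}, we first impose conditions on representations and then transfer them to their traces.

\subsection{Local conditions}\label{ss:local}
Let $v\in S_p$. A lift of $\rb|_{G_v}$ to a coefficient ring is \emph{ordinary} if it preserves a flag lifting the one in (c). Let $\fb_v\subset\ad\bar r$ be the stabilizer of the residual flag. Condition (c) gives $H^0(G_v,\ad\bar r/\fb_v)=0$, so the lifted flag is unique and the condition is closed. It also gives $H^2(G_v,\fb_v)=0$, so the condition is formally smooth.

Let $v\in\Sigma$. By (d), inertia acts unipotently on $\rb$, and so through its tame pro-$p$ quotient. Let $\sigma$ generate this quotient, and let $\phi$ be a Frobenius element with $\phi\sigma\phi^{-1}=\sigma^{q_v}$. A lift $\rho$ is \emph{Steinberg} if inertia acts through this quotient and, in some basis,
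\[
\rho(\phi)=\alpha\cdot\mathrm{diag}(q_v^{n-1},\dots,q_v,1),\qquad \rho(\sigma)=\exp(N),
\]
where $N$ is supported in the entries $(a,a+1)$. The representation $\rb|_{G_v}$ has this form. Indeed, $\log\rb(\sigma)$ lies in the $q_v$-eigenspace of $\ad\rb(\phi)$, and $q_v$ has order greater than $n$. The eigenvalues of $\rb(\phi)$ are distinct. So a Steinberg lift amounts to a free choice of lifts of the $n$ eigenlines, of $\alpha$, and of the $n-1$ maps between consecutive eigenlines. This condition is also closed and formally smooth.

Both conditions are stable under $\Delta$. For the first, note that a subrepresentation of the multiplicity-free representation $\rb|_{G_v}$ is determined by its constituents.

A polarized lift of $\bar r$ is \emph{of type $\cS$} if it factors through $G$, is ordinary at $S_p$, and is Steinberg at $\Sigma$. A deformation is a class of lifts under conjugation by matrices congruent to $1$. Since $\bar r$ is Schur, deformations of type $\cS$ are represented by a coefficient ring $R$ \cite[Prop.\ 2.2.9]{CHT}. Conjugation gives an action of $\Delta$ on $R$. The graded characters of the flags give a map $\Lambda\to R^\Delta$. We write $R^\chi$ for the eigenspace of a character $\chi$ of $\Delta$. As $p$ is odd, $R=\bigoplus_\chi R^\chi$, and $R$ is finite over the coefficient ring $R^\Delta$.

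\subsection{Generalized matrix algebras}
The equality $P=R^\Delta$ below is proved in \cite[\S3]{ANT}. We give a proof because we need the modules $B_{ij}$.

\begin{lem}\label{lem:GMA}
Let $P\subset R$ be the closed $\cO$-subalgebra generated by the traces of elements of $G_F$. The universal deformation has a representative $\rho$ such that
\[
P[\rho(G_F)]=\bigoplus_{i,j}M_{n_i\times n_j}(B_{ij})\subset M_n(R),
\]
for $P$-submodules $B_{ij}=B_{ji}\subset R^{e_ie_j}$ with $B_{ii}=P$. These submodules generate $R$ topologically as a ring, and $P=R^\Delta$.
\end{lem}

\begin{proof}
Take any representative and put $E=P[\rho(G_F)]$. This is a Cayley--Hamilton $P$-algebra with multiplicity-free residual trace. It is stable under the adjoint involution of the pairing. By \cite[Lem.\ 1.4.3, 1.8.2]{BC09}, the block idempotents of $\rb$ lift to self-adjoint orthogonal idempotents of $E$ with sum $1$, and the corresponding corners of $E$ are isomorphic to $M_{n_i}(P)$. After conjugating by a matrix congruent to $1$, we may assume that the matrix units of these corners are the standard ones. Then $E$ has the displayed shape, with $B_{ii}=P$ and $B_{ij}B_{jl}\subset B_{il}$.

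The Gram matrix $H$ of the pairing is now block diagonal, and its $i$-th block normalizes $M_{n_i}(P)$. By the Skolem--Noether theorem, this block lies in $u_i\GL_{n_i}(P)$ for some $u_i\in1+\m_R$. Rescaling the $i$-th block of the basis by $u_i^{-1/2}$, we arrange that $H\in\GL_n(P)$. The stability of $E$ under adjoints then gives $B_{ij}=B_{ji}$.

Let $\delta\in\Delta$. Applying the automorphism $\delta$ of $R$ to $(\rho,H)$ has the same effect as changing basis by $g\delta$, for some $g\equiv1$. This automorphism fixes $P$. It also fixes the entries of the matrix units above, which are $P$-linear combinations of elements $\rho(\gamma)$. So $g$ commutes with the matrix units and is block scalar. Since $H$ is fixed as well, $g^2=1$, and so $g=1$. Thus $\delta$ acts on $B_{ij}$ by $e_ie_j(\delta)$.

A tangent vector to $R$ is determined by its values on the entries of $\rho$ and $H$. So the $B_{ij}$ generate $R$ topologically, and $R^\Delta$ is topologically spanned by the invariant products of their elements. To such a product, attach the multigraph on $\{1,\dots,d\}$ with an edge $\{i,j\}$ for each factor in $B_{ij}$. Invariance says that every vertex has even degree. The multigraph is therefore an edge-disjoint union of cycles. Because $B_{ij}=B_{ji}$, the product along each cycle lies in $B_{ii}=P$.
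\end{proof}

\subsection{Universality}
Since $p>n$, we identify a pseudorepresentation with its trace.

\begin{defn}
Let $B$ be a coefficient ring. A pseudorepresentation $G_F\to B$ is \emph{ordinary of type $\cS$} if it is the trace of a lift of type $\cS$ over some coefficient ring $B'$ containing $B$.
\end{defn}

\begin{prop}\label{prop:universal}
These pseudorepresentations form a functor, represented by $\Rps=R^\Delta$.
\end{prop}

\begin{proof}
A lift over $B'$ with trace in $B$ gives a map $R\to B'$. By Lemma \ref{lem:GMA}, it restricts to a map $R^\Delta\to B$ that depends only on the trace. Conversely, given $R^\Delta\to B$, take $B'=R\otimes_{R^\Delta}B$. This is a coefficient ring, and it contains $B$ as a direct summand.
\end{proof}

\section{New Results}

\subsection{Selmer groups and a presentation of $R$}\label{ss:selmer}
The eigenspaces of $\Delta$ on $\ad\bar r$ are the $G$-modules
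\[
W_0=\bigoplus_i\End(\rb_i),\qquad W_{ij}=\Hom(\rb_j,\rb_i)\oplus\Hom(\rb_i,\rb_j)\quad(i<j),
\]
with characters $1$ and $e_ie_j$. The module $W_{ij}$ is induced from the $G_F$-module $\Hom(\rb_j,\rb_i)$.

For $v\in S_p\cup\Sigma$, let $L_v\subset Z^1(G_v,\ad\bar r)$ be the tangent space of the local condition. Let $C_v=[\ad\bar r\to L_v]$, a subcomplex of $C^\bullet(G_v,\ad\bar r)$ in degrees $0$ and $1$. Let $H^\bullet_\cS$ be the cohomology of
\[
\mathrm{Cone}\Big(C^\bullet(G,\ad\bar r)\oplus\bigoplus_{v\in S_p\cup\Sigma}C_v\longrightarrow\bigoplus_{v\in S_p\cup\Sigma}C^\bullet(G_v,\ad\bar r)\Big)[-1],
\]
and let $H^\bullet_\cS(W)$ be the summand belonging to an eigenspace $W$. The space $H^1_\cS$ is the tangent space of $R/\varpi$. By Shapiro's lemma, $H^1_\cS(W_{ij})$ is a Selmer group for $\Hom(\rb_j,\rb_i)$ over $F$, with Greenberg's condition at $p$. Put
\[
s_{ij}=\dim H^1_\cS(W_{ij}),\qquad t_{ij}=\dim H^2_\cS(W_{ij}),
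\]
and define $s_0$ and $t_0$ in the same way from $W_0$.

For $v\in\Sigma$, the $a$-th eigenline of $\rb(\phi)$ lies in a single constituent. Call its index $i_v(a)$. For $i<j$, put
\[
\beta_{ij}=\#\big\{(v,a):v\in\Sigma,\ 1\leq a<n,\ \{i_v(a),i_v(a+1)\}=\{i,j\}\big\},\qquad\beta=\sum_{i<j}\beta_{ij}.
\]

\begin{lem}\label{lem:euler}
We have $s_{ij}-t_{ij}=\beta_{ij}$ and $s_0-t_0=D-\beta$.
\end{lem}

\begin{proof}
By \eqref{eq:H0} and Poitou--Tate duality, the map
\begin{equation}\label{eq:PT}
H^2(G,\ad\bar r)\longrightarrow\bigoplus_{v\in S}H^2(G_v,\ad\bar r)
\end{equation}
is surjective. Together with \eqref{eq:H0}, this shows that $H^m_\cS=0$ unless $m\in\{1,2\}$. The local and global Euler characteristic formulas then give, for each eigenspace $W$,
\[
\dim H^1_\cS(W)-\dim H^2_\cS(W)=\sum_{v\in S_p\cup\Sigma}\big(\dim L_v(W)-\dim W\big)-\sum_{v\mid\infty}\dim W^{c_v}.
\]

Let $v\mid\infty$, with complex conjugation $c_v$. Since $W_{ij}$ is induced, $\dim W_{ij}^{c_v}=n_in_j$. Since the multiplier is totally odd, $\dim(\ad\bar r)^{c_v}=n(n-1)/2$. By subtraction, $\dim W_0^{c_v}=\sum n_i(n_i-1)/2$.

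Let $v\in S_p$. A first order ordinary lift consists of a lift of the flag and a cocycle valued in $\fb_v$. As $H^2(G_v,\fb_v)=0$, we get
\[
\dim L_v(W)-\dim W=[F_{\tilde v}:\Q_p]\dim(\fb_v\cap W).
\]
Here $\dim(\fb_v\cap W_{ij})=n_in_j$ and $\dim(\fb_v\cap W_0)=\sum n_i(n_i+1)/2$. So the places above $p$ and $\infty$ together contribute $0$ for $W_{ij}$, and $D$ for $W_0$.

Let $v\in\Sigma$, and let $\mathfrak{t}\subset\ad\bar r$ be the centralizer of $\rb(\phi)$. The parameters of \S\ref{ss:local} show that, as a representation of $\Delta$,
\[
L_v\cong(\ad\bar r/\mathfrak{t})\oplus1\oplus\bigoplus_{a=1}^{n-1}e_{i_v(a)}e_{i_v(a+1)}.
\]
The group $\Delta$ acts trivially on the $n$-dimensional space $\mathfrak{t}$. So the virtual representation $L_v-\ad\bar r$ is $\sum_a(e_{i_v(a)}e_{i_v(a+1)}-1)$. Summing over $\Sigma$ gives $\beta_{ij}$ for $W_{ij}$, and $-\beta$ for $W_0$.
\end{proof}

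Let $h=\dim H^1_\cS$. Lift a basis of $\m_R/(\varpi,\m_R^2)$ to eigenvectors for $\Delta$. This gives an equivariant surjection from $Q=\cO\lb x_1,\dots,x_h\rbb$ to $R$, with kernel $I\subset(\varpi,\m_Q^2)$.

\begin{lem}\label{lem:obs}
There is a $\Delta$-equivariant injection $\Hom_k(I/\m_QI,k)\hookrightarrow H^2_\cS$.
\end{lem}

\begin{proof}
This is the usual obstruction map (cf.\ \cite[\S2.2]{CHT}). Lift a representative of the universal deformation to a continuous function $\tilde r:G\to\cG_n(Q/\m_QI)$ with the fixed multiplier. For $v\in S_p\cup\Sigma$, use formal smoothness to lift its restriction to $G_v$ to a homomorphism $\tilde\rho_v$ satisfying the local condition. The failure of $\tilde r$ to be multiplicative, together with the differences between $\tilde r|_{G_v}$ and $\tilde\rho_v$, is a $2$-cocycle of the cone. Its class in $H^2_\cS\otimes I/\m_QI$ is independent of the choices, so it is invariant under $\Delta$. It defines the equivariant map.

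Suppose that a non-zero functional, with kernel $I'/\m_QI$, kills this class. Then the universal deformation lifts to a deformation of type $\cS$ over $Q/I'$, and $Q/I'\to R$ has a section. The section is surjective, because the two rings have the same cotangent space. This contradicts $I'\neq I$.
\end{proof}

\subsection{Finiteness and its consequences}

\begin{lem}\label{lem:finite}
The ring $R$ is finite over $\Lambda$.
\end{lem}

\begin{proof}
Choose a solvable totally real Galois extension $L^+/F^+$, linearly disjoint from the field cut out by $\bar r$ and $\bar\epsilon$, such that $L=FL^+$ satisfies the local hypotheses of Theorem \ref{thm:ANT2} at the places above $S$. This is possible by \cite[Lem.\ 4.1.2]{CHT}. Disjointness preserves (a) and (b). The base change of $\pi$ to $L$ is $\iota$-ordinary. It is Steinberg above $v_0$, and hence cuspidal. Enlarging $\cO$ if necessary, Theorem \ref{thm:ANT2} gives a deformation ring $R_L$ that is finite over the Iwasawa algebra $\Lambda_L$ of $L$.

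Restriction to $G_{L^+}$ defines a map $R_L\to R$, compatible with $\Lambda_L\to\Lambda$. To check the local conditions, recall that our local lifting rings are power series rings over $\cO$. So it is enough to check them on $\Qp$-points, where they follow from the description after Theorem \ref{thm:ANT2}.

Let $B$ be a quotient of $R/\m_\Lambda R$ that is a domain. The map $R_L\to B$ factors through an Artinian ring, and so through $k$. Hence the representation over $B$ has finite image on $G_L$, and therefore on $G_F$. Its traces are algebraic over $k$, so they lie in $k$. By Lemma \ref{lem:GMA}, the image of $R^\Delta$ in $B$ is $k$. As $R$ is finite over $R^\Delta$, we get $B=k$. Thus $R/\m_\Lambda R$ is Artinian, and Nakayama's lemma finishes the proof.
\end{proof}

\begin{prop}\label{prop:ci}
The ring $R$ is a complete intersection, and is finite and free over $\Lambda$. The ideal $I$ is generated by a regular sequence of eigenvectors for $\Delta$. Exactly $t_0$ of them are invariant, and exactly $t_{ij}$ have character $e_ie_j$.
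\end{prop}

\begin{proof}
By Lemmas \ref{lem:euler} and \ref{lem:obs}, the ideal $I$ needs at most $\dim H^2_\cS=h-D$ generators. By Lemma \ref{lem:finite}, $\dim R\leq1+D$, so $I$ has height at least $h-D$. Hence the injection of Lemma \ref{lem:obs} is bijective, and minimal generators of $I$ form a regular sequence. So $R$ is Cohen--Macaulay of dimension $1+D$. It is finite over the regular local ring $\Lambda$ of the same dimension, and so it is free by the Auslander--Buchsbaum formula.
\end{proof}

\subsection{Comparison with the Hecke algebra}

\begin{prop}\label{prop:fibers}
Let $x$ be an arithmetic point, and put $R_x=R\otimes_{\Lambda,x}\Qp$.
\begin{enumerate}
\item For each point $y$ of $R_x$, the representation $\rho_y$ is irreducible, and is isomorphic to $\rho_\Pi$ for some $\Pi\in\cA$ of weight $x$.
\item The algebra $R_x$ is reduced.
\end{enumerate}
\end{prop}

\begin{proof}
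(1) The representation $\rho_y$ is ordinary at the places $\tilde v$ above $p$, and at their conjugates by self-duality. Each of its subquotients inherits the ordinary filtrations, so $\rho_y^{\mathrm{ss}}$ is ordinary too. By Theorem \ref{thm:ANT1}, $\rho_y^{\mathrm{ss}}\cong\rho_\Pi$ for an $\iota$-ordinary RACSDC representation $\Pi$.

By local-global compatibility, $\Pi$ is unramified outside $S$. For $v\in\Sigma$, the component $\Pi_{\tilde v}$ has the supercuspidal support of an unramified twist of the Steinberg representation. It is generic, so it is that twist. Thus $\Pi$ lies in $\cA$ and has weight $x$. Moreover, $\rho_\Pi(I_{v_0})$ contains a regular unipotent element. The restriction of $\rho_\Pi$ to the normal subgroup $G_{F(\zeta_{p^\infty})}\supset I_{v_0}$ is therefore both semisimple and indecomposable. So it is irreducible, and $\rho_y\cong\rho_\Pi$.

(2) Consider a tangent vector to $R_x$ at $y$. It is given by a map $R\to K[\varepsilon]/(\varepsilon^2)$ that restricts to $x$ on $\Lambda$, with $K/\Q_p$ finite. It defines a first order deformation $\tilde r$ of $r_y$, and so a class in $H^1(G,\ad r_y)$.

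We claim that $\tilde r|_{G_v}$ is de Rham for $v\in S_p$. It has a filtration whose graded pieces $V_1,\dots,V_n$ are free of rank one over $K[\varepsilon]/(\varepsilon^2)$, with inertia acting on $V_a$ by $x\circ\psi_{v,a}$. So $V_a$ is the tensor product of a de Rham character and an unramified representation. Suppose that the extension $V_{<b}$ of $V_1,\dots,V_{b-1}$ is de Rham. Then $Y=\Hom_K(V_b,V_{<b})$ is de Rham, with negative Hodge--Tate weights $h_{\tau,a}-h_{\tau,b}$. Hence $H^1(G_v,Y\otimes B_{\mathrm{dR}}^+)=0$, and every extension of $V_b$ by $V_{<b}$ is de Rham. The claim follows by induction.

By Theorem \ref{thm:adj}, the class of $\tilde r$ is zero. So $\tilde r$ is conjugate to $r_y$ by a matrix $1+\varepsilon X$. Some coefficient ring inside $K[\varepsilon]/(\varepsilon^2)$ contains the entries of $\tilde r$, of $r_y$ and of $\varepsilon X$. Over this ring the two lifts define the same deformation. So the tangent vector is zero.
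\end{proof}

\begin{thm}\label{thm:main}
Under the hypotheses of \S\ref{ss:residual}, there is an isomorphism of $\Lambda$-algebras
\[
\Rps\xrightarrow{\ \sim\ }\T
\]
taking characteristic polynomials of Frobenius elements to Hecke polynomials. The algebra $\T$ is finite and free over $\Lambda$, and hence Cohen--Macaulay. It is the ring of $\Delta$-invariants of the reduced complete intersection $R$.
\end{thm}

\begin{proof}
Let $\Pi\in\cA$. By \S\ref{ss:residual}, a polarization of $\rho_\Pi$ is conjugate to a lift of $\bar r$ over a coefficient ring in $\overline{\Z}_p$. Its ordinary flags reduce to flags with the characters $\bar\chi_{v,a}$, and so to the flags of (c). At $v\in\Sigma$, inertia is unipotent and the eigenvalues of $\phi$ form a geometric progression of ratio $q_v$. The argument given for $\rb$ in \S\ref{ss:local} shows that the lift is Steinberg. So $\Pi$ gives a point of $R$ above its weight. The restriction of this point to $\Rps$ depends only on $\Pi$. We obtain a map of $\Lambda$-algebras
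\[
\Phi:\Rps\longrightarrow\prod_{\Pi\in\cA}\Qp .
\]

The ring $\Rps$ is a direct summand of $R$, so it is finite and free over $\Lambda$. In particular, its $\Lambda$-subalgebras are closed. By Lemma \ref{lem:GMA} and the Chebotarev density theorem, it is generated over $\Lambda$ by the coefficients of the characteristic polynomials of Frobenius elements. So the image of $\Phi$ is $\T$.

Let $f\in\ker\Phi$, and let $x$ be arithmetic. By Proposition \ref{prop:fibers}(1), $f$ vanishes at every point of $R_x$. By Proposition \ref{prop:fibers}(2), it is zero in $R_x$. So the coordinates of $f$ in a $\Lambda$-basis of $R$ vanish at all arithmetic points, and $f=0$. The same argument applies to a nilpotent element of $R$.
\end{proof}

\begin{rem}
The graded characters of the universal flags take values in $R^\Delta$. So $\T$ contains the normalized $U$-operators at $p$, although we did not include them. Also, for an $\cO$-valued arithmetic point $x$, the ring $\Rps\otimes_{\Lambda,x}\cO$ is $\cO$-flat and has reduced generic fiber. It is therefore the Hecke algebra of the members of $\cA$ of weight $x$. This is an $R=\T$ theorem in each fixed weight.
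\end{rem}

\section{Applications}

From now on we identify $\T$ with $R^\Delta$. Put $\bar R=R/\m_\Lambda R$. By Proposition \ref{prop:ci},
\begin{equation}\label{eq:fiber}
\bar R=k\lb x_1,\dots,x_h\rbb/(F_1,\dots,F_h),
\end{equation}
where the $F_l$ are the reductions of the generators of $I$, together with invariant lifts of the $D$ variables of $\Lambda$.

\subsection{Gorensteinness}
Define a character of $\Delta$ by
\[
\eta=\prod_{v\in\Sigma}e_{i_v(1)}e_{i_v(n)}.
\]
It depends only on the restrictions of the $\rb_i$ to the places of $\Sigma$.

\begin{thm}\label{thm:dual}
The dualizing module $\Hom_\Lambda(\T,\Lambda)$ is isomorphic to $R^\eta$. In particular, if $\eta=1$, then $\T$ is Gorenstein.
\end{thm}

\begin{proof}
In \eqref{eq:fiber}, write $F_l=\sum_ma_{lm}x_m$. We may take $a_{lm}$ to be an eigenvector whose character is the product of those of $F_l$ and $x_m$. The socle of the Artinian complete intersection $\bar R$ is a line, spanned by $\det(a_{lm})$ \cite[\S2]{dSRS}. So $\Delta$ acts on it by the product of the characters of all the $F_l$ and all the $x_m$. By Proposition \ref{prop:ci} and Lemma \ref{lem:euler}, this product is
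\[
\prod_{i<j}(e_ie_j)^{s_{ij}+t_{ij}}=\prod_{i<j}(e_ie_j)^{\beta_{ij}}=\prod_{v\in\Sigma}\prod_{a=1}^{n-1}e_{i_v(a)}e_{i_v(a+1)}=\eta .
\]

Each $R^\chi$ is free over $\Lambda$. So there is a $\Lambda$-linear map $\lambda:R\to\Lambda$ that vanishes on $R^\chi$ for $\chi\neq\eta$, and whose reduction is non-zero on the socle of $\bar R$. Every non-zero ideal of $\bar R$ contains the socle. Hence the pairing $(f,g)\mapsto\lambda(fg)$ is perfect modulo $\m_\Lambda$, and so it is perfect. It pairs $R^\Delta$ trivially with every eigenspace other than $R^\eta$. It therefore gives a $\T$-linear isomorphism $R^\eta\cong\Hom_\Lambda(\T,\Lambda)$.
\end{proof}

When $d=2$, we write $s=s_{12}$ and $t=t_{12}$, so that $s=\beta+t$ and $\beta\geq1$. We also write $R=\T\oplus R^-$.

\begin{cor}\label{cor:type}
Let $d=2$. The Cohen--Macaulay type of $\T$ is $1$ if $\beta$ is even, and is $\beta+t$ if $\beta$ is odd. Thus $\T$ is Gorenstein if and only if either $\beta$ is even, or $\beta=1$ and $H^2_\cS(W_{12})=0$.
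\end{cor}

\begin{proof}
We have $\eta=(e_1e_2)^\beta$. If $\beta$ is odd, the type is the minimal number of generators of $R^-$ over $\T$. Since $\m_R=\m_\T\oplus R^-$, the minus part of $\m_R/(\varpi,\m_R^2)$ is $R^-/\m_\T R^-$. Its dimension is $s$.
\end{proof}

\subsection{The reducibility ideal}
Let $d=2$. In the notation of Lemma \ref{lem:GMA}, we have $R^-=B_{12}$. So the reducibility ideal of the pseudorepresentation over $\T$ is $J=B_{12}B_{21}=(R^-)^2$. Let $X=R^-/JR^-$. This is the conormal module of the reducible locus in $\mathrm{Spec}\,R$, and $X\otimes_\T k$ is dual to $H^1_\cS(W_{12})$. The case $\beta=1$ is the closest analog of \cite{WWE}, with $H^2_\cS(W_{12})$ in the role of the even part of the class group.

\begin{cor}\label{cor:vandiver}
Let $d=2$ and $\beta=1$. Then $\T/J$ is a complete intersection of dimension $\dim\T-1$, and
\[
J/J^2\cong\Sym^2_{\T/J}X.
\]
The following are equivalent: $\T$ is a complete intersection; $\T$ is Gorenstein; $J$ is principal; $H^2_\cS(W_{12})=0$.
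\end{cor}

\begin{proof}
By Proposition \ref{prop:ci}, we can write $R=B\lb x_1,\dots,x_s\rbb/(f_1,\dots,f_{t_0},g_1,\dots,g_t)$. Here $B$ is a power series ring over $\cO$ in $s_0$ variables, the $f_l$ are even in the $x_i$, and the $g_j$ are odd. Let $C$ be the ring of even power series, and let $\mathfrak{a}\subset C$ be the ideal generated by the $x_ix_j$. Then $\T=C/(f_l,x_ig_j)$, the ideal $J$ is the image of $\mathfrak{a}$, and $\T/J=B/(f_l(0))$.

Since $\T$ is finite and free over $\Lambda$, each of its irreducible components has a point of arithmetic weight. By Proposition \ref{prop:fibers}(1), $J$ does not vanish at such a point. So $\dim\T/J\leq D$. By Lemma \ref{lem:euler}, $D=\dim B-t_0$. Hence the $f_l(0)$ form a regular sequence, which proves the first assertion.

Suppose that $\sum a_lf_l\in\mathfrak{a}$, with $a_l\in C$. Then $(a_l(0))$ is a relation among the $f_l(0)$, and so it is a combination of Koszul relations. Subtracting the same combination of Koszul relations among the $f_l$, we may assume that each $a_l$ lies in $\mathfrak{a}$. It follows that
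\[
J/J^2=\mathfrak{a}\big/\big(\mathfrak{a}^2+(f_l)\mathfrak{a}+(x_ig_j)\big).
\]
This is the module of quadratic forms in the $x_i$ over $\T/J$, modulo multiples of the linear parts of the $g_j$. The module $X$ is generated by the $x_i$, with these linear parts as relations. So $J/J^2\cong\Sym^2X$.

In particular, $J$ needs exactly $s(s+1)/2$ generators, where $s=1+t$. So $J$ is principal if and only if $t=0$. By Corollary \ref{cor:type}, this is equivalent to Gorensteinness. Finally, if $t=0$, then $\T=B\lb x_1^2\rbb/(f_1,\dots,f_{t_0})$, which is a complete intersection because its dimension is $1+D$.
\end{proof}

\subsection{Counting congruences}
Ribet's method \cite{Ri} produces a Selmer class from a congruence. The next theorem goes in the other direction: each independent Selmer class doubles the number of congruences that must exist.

\begin{thm}\label{thm:count}
The number of $\Pi\in\cA$ of a given arithmetic weight is $m=\mathrm{rank}_\Lambda\T$. With $s=\sum_{i<j}s_{ij}$, we have
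\[
m\geq2^{s-d+1}.
\]
If $d=2$, then $m\geq2^{\beta-1}3^{s-\beta}$.
\end{thm}

\begin{proof}
Let $x$ be arithmetic. The algebra $\T\otimes_{\Lambda,x}\Qp=R_x^\Delta$ is reduced of dimension $m$. By Proposition \ref{prop:fibers}(1) and strong multiplicity one, its points correspond to the $\Pi\in\cA$ of weight $x$. They are also the $\Delta$-orbits of points of $R_x$. The subgroup $\{\pm1\}$ of scalars acts trivially. If any other $\delta\in\Delta$ fixed a point $y$, then $y$ would kill $B_{ij}$ whenever $e_i(\delta)\neq e_j(\delta)$, and $\rho_y$ would be reducible. So every orbit has $2^{d-1}$ elements, and
\[
\dim_k\bar R=\mathrm{rank}_\Lambda R=2^{d-1}m.
\]

We use the standard fact that the colength of a system of parameters in a power series ring over $k$ is at least the product of the orders of its members. The variables of $\Lambda$ are invariant, so $\bar R$ has embedding dimension $e\geq s$. A minimal presentation of the complete intersection $\bar R$ has $e$ relations, each of order at least $2$. Hence $\dim_k\bar R\geq2^s$.

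Now let $d=2$. The presentation \eqref{eq:fiber} has $s_0$ invariant variables and $t_0+D=s_0+\beta$ invariant relations. It has $s-\beta$ anti-invariant relations, and these have no linear term. Replace each invariant variable by the square of a new variable. This multiplies the colength by $2^{s_0}$. The invariant relations now have order at least $2$. Each monomial of an anti-invariant relation now has odd degree greater than $1$, so these relations have order at least $3$. Therefore $2^{s_0}\dim_k\bar R\geq2^{s_0+\beta}3^{s-\beta}$, and $\dim_k\bar R=2m$.
\end{proof}

\subsection{Examples}

\begin{eg}
The hypotheses can be met for every $n$, with $\rb$ a sum of $n$ characters. Let $K=\Q(\sqrt{-7})$, and let $\psi$ be the Hecke character of an elliptic curve of conductor $49$ with complex multiplication by $K$. Let $p>6n^2$ split in $K$. Looking at inertia above $p$, we see that $(\bar\psi,\bar\psi^c):G_K\to(\mathbb{F}_p^\times)^2$ is surjective. Let $u$ generate $\mathbb{F}_p^\times$, and choose a split prime $\ell=\mathfrak{l}\bar{\mathfrak{l}}$ with $(\psi(\mathfrak{l}),\psi(\bar{\mathfrak{l}}))\equiv(u^2,u)$. Then $\ell\equiv u^3$, and the weight $4$ theta series of $\psi^3$ has $a_\ell\equiv\ell(\ell+1)$. By level raising \cite{Di}, it is congruent to a weight $4$ newform $f$, of level dividing $49\ell$, that is Steinberg at $\ell$. The form $f$ is ordinary, since its weight is less than $p$ and its residual representation is reducible at $p$.

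Let $F^+$ be a real quadratic field in which $p$ and $\ell$ split, with the same completion as $K$ at $7$. Put $F=KF^+$. By \cite{NT21b} and base change, $\Sym^{n-1}(\rho_f|_{G_F}\otimes\psi^{-2})$ comes from an $\iota$-ordinary RACSDC representation $\pi$. Its residual representation is a sum of $n$ conjugate self-dual characters, with consecutive ratios $\xi=(\bar\psi/\bar\psi^c)^3$. Let $S$ be the set of places above $7\ell p$, and let $\Sigma$ consist of the two places above $\ell$.

The character $\xi$ has order at least $(p-1)/6$ on $G_{F(\zeta_p)}$, which gives (a). The ratios of the constituents have order greater than $n$, so $\rb$ is not induced \cite[Lem.\ 5.1]{NT21a}. Its image has order prime to $p$. An element with $\bar\psi=\bar\psi^c=u$ acts trivially on $\ad\rb$ and moves $\zeta_p$. The extension $F^+(\zeta_p)/F^+$ is totally ramified above $p$, so it does not contain $F$. This gives (b). On inertia above $p$ we have $\xi=\bar\epsilon^{\pm3}$, which gives (c), and (d) holds by the choice of $\ell$. Each place of $\Sigma$ contributes $e_1e_n$ to $\eta$. So $\eta=1$, and $\T$ is Gorenstein.
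\end{eg}

\begin{eg}
The Selmer groups in our theorems can be arbitrarily large. Start with any data as in \S\ref{ss:residual}, and add to $S$ any $b$ places that split completely in the field cut out by $\bar r$ and $\bar\epsilon$. The hypotheses and the character $\eta$ are unchanged. By the surjectivity of \eqref{eq:PT}, the space $H^2_\cS(W_{ij})$ maps onto the sum of the $H^2(G_v,W_{ij})$ over the new places. So $s_{ij}\geq t_{ij}\geq2n_in_jb$. If $\eta=1$, all of these Hecke algebras are Gorenstein. If $d=2$ and $\eta\neq1$, their Cohen--Macaulay types tend to infinity with $b$.
\end{eg}

\end{document}
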